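\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem*{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}

\begin{document}
\title{The two-family forbidden intersection problem\\ for permutations, in the whole range.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M(n,t)$ be the largest value of $|\A||\B|$, where $\A$ and $\B$ are families of permutations of $\{1,\ldots,n\}$ and no member of $\A$ agrees with a member of $\B$ on exactly $t-1$ points. We prove that, uniformly for all $1\le t\le n$,
\[
M(n,t)=n^{O(1)}\max\left\{(n-t)!,\ \frac{n!}{2^n}\binom{n}{\lfloor t/2\rfloor}\right\}^2 .
\]
Ellis obtained an asymptotically sharp bound for $t=2$. Keller, Lifshitz and Sheinfeld proved that $M(n,t)=((n-t)!)^2$ for $t\le cn/\log n$, and showed that this formula fails soon afterwards. Our result covers the entire remaining range. It gives a two-family Frankl--R\"odl theorem for the symmetric group, and an isoperimetric inequality for its Hamming metric, in both of which the density threshold is sharp up to a polynomial factor.
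\end{abstract}

\section{Introduction}

How large can a family of sets be if one intersection size is forbidden? This question of Erd\H{o}s has answers of two kinds. When the forbidden size $t-1$ is small, the best construction is to fix $t$ points: Frankl and F\"uredi \cite{FF} proved this for families of $k$-element subsets of $[n]=\{1,\ldots,n\}$, when $k\ge 2t$ and $n$ is large. When the forbidden size is linear in $n$, Frankl and R\"odl \cite{FR} proved that the family must be exponentially sparse. Their proof, and many of its applications, concern two families: if $\varepsilon n\le \ell\le(1/2-\varepsilon)n$, and no set in $\A\subset 2^{[n]}$ meets a set in $\B\subset 2^{[n]}$ in exactly $\ell$ points, then $|\A||\B|\le(4-\eta)^n$ for some $\eta=\eta(\varepsilon)>0$.

We study the corresponding question in the symmetric group $S_n$. Two permutations $\sigma,\tau$ \emph{agree} at $i$ if $\sigma(i)=\tau(i)$. A pair of families $\A,\B\subset S_n$ is \emph{cross $t$-intersecting} if each $\sigma\in\A$ agrees with each $\tau\in\B$ on at least $t$ points. The pair \emph{avoids} $\ell$ if no $\sigma\in\A$ agrees with any $\tau\in\B$ on exactly $\ell$ points. Put
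\[
M(n,t)=\max\{|\A||\B| :\ \A,\B\subset S_n \textrm{ and the pair avoids } t-1\}.
\]
Taking $\A=\B$ to be the stabilizer of $t$ points shows that $M(n,t)\ge((n-t)!)^2$.

Ellis \cite{Ellis} began the study of forbidden intersections in $S_n$. He proved that $M(n,2)\le(1+O(1/n))((n-2)!)^2$, and used this to solve the one-family problem for $t=2$ and large $n$. He conjectured that for each $t$, and for $n$ large, a single family avoiding $t-1$ has size at most $(n-t)!$. Ellis and Lifshitz \cite{EL} proved the conjecture, and Kupavskii and Zakharov \cite{KZ} extended it to $t$ as large as roughly $n^{1/3}$. For $t$ linear in $n$, Keevash and Long \cite{KL} proved a one-family bound of the form $(n!)^{1-\eta}$.

The strongest two-family result is due to Keller, Lifshitz and Sheinfeld \cite{KLS}. They proved that $M(n,t)=((n-t)!)^2$ whenever $t\le cn/\log n$. They also observed that this is false for $t\ge(1+\varepsilon)n/\log_2 n$ and $n$ large: the permutations which preserve the two halves of $[n]$ never agree with those which exchange them. We know of no earlier determination of even the exponential order of $M(n,t)/(n!)^2$ when $t$ is linear in $n$.

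In this paper, we find $M(n,t)$ up to a polynomial factor, for every $t$. Write
\[
b(n,t)=2^{-n}\binom{n}{\lfloor t/2\rfloor}.
\]

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that for all $n\ge2$ and all $1\le t\le n$,
\[
n^{-C}\ \le\ \frac{M(n,t)}{\max\{(n-t)!,\ b(n,t)\,n!\}^2}\ \le\ n^{C}.
\]
\end{theorem}

The second term in the maximum takes over at $t=(1+o(1))n/\log_2 n$. It comes from the following pair: $\A$ consists of permutations which send about $t/2$ points to the opposite half of $[n]$, and $\B$ consists of permutations which keep about $t/2$ points in their own half. In this pair, \emph{every} number of agreements from $t-1$ upwards is missing. So, once $t$ is past the transition, forbidding one value costs the same as forbidding all larger values too, up to a polynomial factor. We obtain the following analogue of the Frankl--R\"odl theorem. (All logarithms without a base are natural.)

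\begin{corollary}\label{cor:FR}
There is an absolute constant $C$ such that the following holds for $n\ge 3$ and $1\le s\le n$. If $\A,\B\subset S_n$ and $|\A||\B|\ge n^C(b(n,s)\,n!)^2$, then for every integer $\ell$ with
\[
\frac{n\log 2}{\log n-1}\le \ell<s,
\]
some $\sigma\in\A$ and some $\tau\in\B$ agree on exactly $\ell$ points.
\end{corollary}

The proof also gives an isoperimetric inequality, with no restriction on $s$.

\begin{corollary}\label{cor:iso}
There is an absolute constant $C$ such that the following holds for $n\ge2$ and $1\le s\le n$. If each $\sigma\in\A$ agrees with each $\tau\in\B$ on fewer than $s$ points, then $|\A||\B|\le n^C(b(n,s)\,n!)^2$.
\end{corollary}

The pair described above shows that the threshold in both corollaries is best possible, apart from the value of $C$. For comparison, Maurey's concentration inequality \cite{Maurey} bounds the product of the densities in Corollary \ref{cor:iso} by $O(\exp(-c(n-s)^2/n))$, for some constant $c>0$.

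The outline of our argument follows \cite{KLS}. We repeatedly restrict both families to a common value at one point, restore their pseudorandomness by restricting one family at a time, and finish with the spread lemma. The first step uses the spread approximation of Kupavskii and Zakharov \cite{KZ}, and the idea of tracking the product of two densities goes back to \cite{FR}. There are two new ingredients. First, in \cite{KLS} the common value is found by hypercontractivity. We find it by an entropy estimate and a two-variable inequality which is tight for the extremal pair, and which applies at all the densities we need. Second, we arrange the one-sided restrictions so that they lose nothing, and so that they never carry the number of agreements past the forbidden value.

Our methods do not give the exact value of $M(n,t)$, and the constant $C$ is large. For $t\le cn/\log n$, the exact result of \cite{KLS} is of course stronger than Theorem \ref{thm:main}. We make no progress on the one-family problem, where the second construction is unavailable.

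\section{Notation, background and tools}

We identify $\sigma\in S_n$ with the set of \emph{cells} $\{(i,\sigma(i)):i\in[n]\}$, so that $\sigma$ and $\tau$ agree on $|\sigma\cap\tau|$ points. A \emph{matching} is a set of cells with no two in the same row or column. A \emph{board of order $k$} is a set $X=I\times J$, where $I,J\subset[n]$ and $|I|=|J|=k$.

A \emph{family on $X$} is a non-empty set $\A$ of matchings of size $k$ contained in $X$. Its \emph{density} is $\mu(\A)=|\A|/k!$. For a matching $S\subset X$, the \emph{link} of $S$ is
\[
\A(S)=\{\sigma\setminus S:\ S\subset\sigma\in\A\}.
\]
Its density is computed on the board of order $k-|S|$ obtained by deleting the rows and columns of $S$, and is zero if the link is empty. For a single cell $x$, we write $\A(x)$ for $\A(\{x\})$. Probabilities involving a member of a family always refer to the uniform distribution on that family.

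\begin{definition}
Let $\beta,\Pi\ge1$. A family $\A$ on $X$ is \emph{$(\beta,\Pi)$-global} if
$\mu(\A(S))\le\Pi\beta^{|S|}\mu(\A)$ for every matching $S\subset X$.
\end{definition}

If $\A$ is $(\beta,\Pi)$-global, and $\A'\subset\A$ has $|\A'|\ge|\A|/D$, then $\A'$ is $(\beta,D\Pi)$-global.

\subsection*{Background results}

We quote two theorems. The first is needed only to produce the term $(n-t)!$ in Theorem \ref{thm:main}.

\begin{theorem}[Keller, Lifshitz, Minzer, Sheinfeld \cite{KLMS}]\label{thm:KLMS}
There is an absolute constant $c\in(0,1/2]$ such that if $1\le t<cn$, and $\A,\B\subset S_n$ are cross $t$-intersecting, then $|\A||\B|\le((n-t)!)^2$.
\end{theorem}

The second is the spread lemma of Alweiss, Lovett, Wu and Zhang \cite{ALWZ}, in a later, sharper form. It is a special case of \cite[Theorem 4]{KZ}, where it is attributed to Tao.

\begin{theorem}\label{thm:spread}
There is an absolute constant $C_0$ with the following property. Let $n\ge2$, and let $\A$ be a non-empty family of subsets of a finite set $\Omega$, each of size at most $n$. Suppose that $r\ge C_0\log n$, and that a random $\sigma\in\A$ satisfies $\Pr[S\subset\sigma]\le r^{-|S|}$ for all $S\subset\Omega$. Then a uniformly random subset of $\Omega$ contains a member of $\A$ with probability greater than $1/2$.
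\end{theorem}

From now on, $c$ denotes the constant in Theorem \ref{thm:KLMS}, and we fix the absolute constants
\[
\gamma=\max\{4e^4,\,4^{1/c}\},\qquad h_1=\lceil4e^2\gamma\rceil,\qquad K=2h_1,\qquad C_1=7000.
\]

\subsection*{Preliminary results}

The first two lemmas are standard. We call $S$ a \emph{$\beta$-kernel} of a family $\A$ on $X$ if it maximizes $\beta^{-|S|}\mu(\A(S))$ among all matchings $S\subset X$.

\begin{lemma}\label{lem:kernel}
If $S$ is a $\beta$-kernel of $\A$, then $\mu(\A(S))\ge\beta^{|S|}\mu(\A)$, and $\A(S)$ is $(\beta,1)$-global.
\end{lemma}
\begin{proof}
Compare $S$ with the empty matching, and with the matchings containing $S$.
\end{proof}

\begin{lemma}\label{lem:hits}
Let $\A$ be a $(\beta,\Pi)$-global family on a board of order $k\ge1$, let $\sigma\in\A$ be random, and let $T$ be any set of cells. Then
\begin{align}
\Pr[T\subset\sigma]&\le\Pi(e\beta/k)^{|T|},\label{eq:spread}\\
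\Pr[\sigma\cap T\ne\emptyset]&\le e\Pi\beta|T|/k.\label{eq:onehit}
\end{align}
If $|T|\le2k$, then for every integer $h\ge1$,
\begin{equation}\label{eq:manyhits}
\Pr[|\sigma\cap T|\ge h]\le\Pi(2e^2\beta/h)^h.
\end{equation}
\end{lemma}
\begin{proof}
For (\ref{eq:spread}), we may assume that $T$ is a matching in the board, of size $s$ say. Then
\[
\Pr[T\subset\sigma]=\frac{\mu(\A(T))}{\mu(\A)}\cdot\frac{(k-s)!}{k!},
\]
and $k!/(k-s)!\ge(k!)^{s/k}\ge(k/e)^s$. The other two inequalities follow from (\ref{eq:spread}) and the union bound, using $\binom{2k}{h}\le(2ek/h)^h$.
\end{proof}

For $0\le\delta\le1$, and for real numbers $m>0$ and $0\le d\le m$, define
\[
g(\delta)=(1+\delta)\log(1+\delta)+(1-\delta)\log(1-\delta),\qquad \varphi(m,d)=m\,g(d/m),
\]
where $0\log0=0$.

\begin{lemma}\label{lem:phi}
The function $\varphi$ has the following properties.
\begin{enumerate}
\item[(i)] It is non-decreasing in $d$ and non-increasing in $m$, and
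$0\le\varphi(m,d)\le(d^2/m)\log4\le m\log4$.
\item[(ii)] If $0<d\le m-1$, then $\varphi(m-1,d)\ge\varphi(m,d)-\log(1-d^2/m^2)$.
\item[(iii)] For integers $1\le t\le n$, we have $\exp(-\varphi(n,n-t+1))\le(n+1)^2\,b(n,t)^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $g(\delta)=\sum_{j\ge1}\delta^{2j}/(j(2j-1))$ and $g(1)=\log4$. Also, $\partial\varphi/\partial m=\log(1-d^2/m^2)$. These facts give (i). Since the derivative is increasing in $m$, integrating it from $m-1$ to $m$ gives (ii).

For (iii), let $\eta(z)=-z\log z-(1-z)\log(1-z)$, so that $g(\delta)=\log4-2\eta((1-\delta)/2)$. Put $j=\lfloor t/2\rfloor$. As $(t-1)/2\le j\le n/2$, we have
\[
\exp(-\varphi(n,n-t+1))\le4^{-n}e^{2n\eta(j/n)}.
\]
Now use the standard inequality $e^{n\eta(j/n)}\le(n+1)\binom nj$.
\end{proof}

\section{An entropy bound}

Let $\A$ be a family on a board $X$ of order $k\ge 1$. We define the \emph{profile} of $\A$ by
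\[
p_x=\frac{\mu(\A(x))}{\mu(\A)}=k\Pr[x\in\sigma]\qquad(x\in X).
\]
The profile has mean $1$ on $X$. Our first lemma bounds the density of a family in terms of its profile. The proof is a weighted version of Radhakrishnan's proof of Br\'egman's theorem \cite{Rad}; estimates of this type appear in the work of Cuckler and Kahn \cite{CK} and of Anari and Rezaei \cite{AR}.

\begin{lemma}\label{lem:entropy}
With the notation above,
\[
\log\mu(\A)\le-\frac1k\sum_{x\in X}p_x\log p_x+(1+\log k)\Big(1+\frac1{k^2}\sum_{x\in X}p_x^2\Big).
\]
\end{lemma}
\begin{proof}
Let $\sigma\in\A$ be random, and let $P_{ij}=\Pr[\sigma(i)=j]=p_{(i,j)}/k$. Fix an ordering of the rows. Let $N_i$ be the sum of $P_{ij}$ over the columns $j$ which $\sigma$ does not use in the rows preceding $i$. Given the values of $\sigma$ on those rows, the numbers $P_{ij}/N_i$ form a probability distribution on the unused columns, and its support contains every possible value of $\sigma(i)$. The chain rule for entropy and Gibbs' inequality therefore give
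\[
\log|\A|\le\sum_i\mathbb{E}\log\frac{N_i}{P_{i\sigma(i)}}.
\]

We average this over the ordering obtained by giving the rows independent uniform labels in $[0,1]$. Fix $\sigma$ and $i$, and put $P=P_{i\sigma(i)}$. If row $i$ has label $1-y$, then each other row comes later with probability $y$, so the conditional mean of $N_i$ is $P+(1-P)y$. By Jensen's inequality, the mean of $\log N_i$ is at most
\[
\int_0^1\log(P+(1-P)y)\,dy=-1+\frac{P\log(1/P)}{1-P}\le-1+P(1+\log(1/P)).
\]
Here we used $P\log(1/P)\le1-P$; the final bound also holds when $P=1$. Hence
\[
\log|\A|\le\sum_{i,j}P_{ij}\log(1/P_{ij})-k+\sum_{i,j}P_{ij}^2(1+\log(1/P_{ij})).
\]
The first sum equals $k\log k-\frac1k\sum_xp_x\log p_x$. The function $P^2(1+\log(1/P))$ is increasing on $[0,1]$, so it is at most $(1+\log k)\max\{P^2,k^{-2}\}$. Thus the second sum is at most $(1+\log k)(1+k^{-2}\sum_xp_x^2)$. Subtracting $\log k!\ge k\log k-k$ completes the proof.
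\end{proof}

The next lemma is the source of the function $g$. Equality holds in it when $\{p,q\}=\{1+\delta,1-\delta\}$, and these are essentially the values taken by the profiles of the extremal pair.

\begin{lemma}\label{lem:twovar}
For each $\delta\in(0,1)$ there is $a\in[0,2]$ such that the function
\[
\Delta(p,q)=p\log p+q\log q-g(\delta)-a(p+q-2)
\]
is non-negative whenever $p,q\ge0$ and $pq\le1-\delta^2$. Moreover, $\Delta(p,q)\ge p$ if $p\ge e^4$, and $\Delta(p,q)\ge q$ if $q\ge e^4$.
\end{lemma}
\begin{proof}
Put $w=\sqrt{1-\delta^2}$. For $s\ge0$, let $\psi(s)$ be the minimum of $p\log p+q\log q$ subject to $p,q\ge0$, $p+q=s$ and $pq\le w^2$. By convexity and symmetry, the minimum occurs when $|p-q|$ is as small as possible.

If $0<s<2w$, then $p=q=s/2$, so $\psi'(s)=1+\log(s/2)$. If $s>2w$, then $\{p,q\}=\{we^{z},we^{-z}\}$, where $s=2w\cosh z$ and $z>0$. In this case
\[
\psi(s)=s\log w+2wz\sinh z,\qquad\psi'(s)=1+\log w+z\coth z.
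\]
So $\psi'$ increases on each of the two intervals, and it jumps upwards at $s=2w$. As $\psi$ is continuous, it is convex.

At $s=2$ the minimizer is $\{p,q\}=\{1+\delta,1-\delta\}$, so $\psi(2)=g(\delta)$ and $\tanh z=\delta$. Take $a=\psi'(2)$. Then $\Delta\ge0$ on the stated region, since $\psi$ lies above its tangent at $2$. We have $a\ge0$ because $\psi(2)\ge0=\psi(0)$. Also,
\[
a=1+\log w+\frac z\delta=2+\frac1{2\delta}\int_{1-\delta}^{1+\delta}\log y\,dy\le2.
\]

Finally, $q\log q-2q\ge-e$ and $g(\delta)\le\log4$, so $\Delta(p,q)\ge p\log p-2p-5$. This is at least $p$ when $p\ge e^4$. The statement about $q$ is symmetric.
\end{proof}

\section{A result for global families}

In this section, we show that two global families of large enough density cannot avoid any value. We assume throughout that $n$ is larger than a suitable absolute constant. Our restrictions will leave the two families on slightly different boards, so we work in the following setting.

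\begin{definition}
A \emph{configuration} is a tuple $(\A,\B,m,\ell)$ with the following properties.
\begin{itemize}
\item $\A$ and $\B$ are families on boards $X$ and $Y$, both contained in a board of order $m\le n$.
\item $\ell$ is an integer with $0\le\ell\le m-\sqrt n$.
\item $|\sigma\cap\tau|\ne\ell$ for all $\sigma\in\A$ and $\tau\in\B$.
\end{itemize}
If $X$ and $Y$ have orders $k_1$ and $k_2$, then the \emph{defect} of the configuration is $u=(m-k_1)+(m-k_2)$, and its \emph{weight} is
\[
W=\mu(\A)\,\mu(\B)\exp\big(\varphi(m,m-\ell)-4u\big).
\]
\end{definition}

If $W\ge1$, then $4u\le m\log4$ by Lemma \ref{lem:phi}(i). Hence
\begin{equation}\label{eq:orders}
k_1,k_2\ge m/2\ge\sqrt n/2\qquad\textrm{whenever } W\ge1.
\end{equation}

We will use two operations, neither of which decreases the weight. The first fixes a cell in both families.

\begin{lemma}\label{lem:common}
Let $(\A,\B,m,\ell)$ be a configuration with $\ell\ge1$ and weight $W\ge n^{C_1}$. Let $p$ and $q$ be the profiles of $\A$ and $\B$, and suppose that both are bounded by $n^{1/4}$. Then there is a cell $x\in X\cap Y$ with $p_xq_x\ge1/m$, such that $(\A(x),\B(x),m-1,\ell-1)$ is a configuration of weight at least $W$.
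\end{lemma}
\begin{proof}
Put $d=m-\ell$ and $\delta=d/m\in(0,1)$. It suffices to find $x\in X\cap Y$ with $p_xq_x\ge1-\delta^2$. Indeed, $1-\delta^2\ge1-\delta\ge1/m$. Passing to the links of $x$ preserves $d$ and the defect, and gives families which avoid $\ell-1$. It multiplies the weight by
\[
p_xq_x\exp\big(\varphi(m-1,d)-\varphi(m,d)\big),
\]
which is at least $1$ by Lemma \ref{lem:phi}(ii).

Suppose that there is no such cell. Extend $p$ and $q$ by zero to all $m^2$ cells of the common board. Then $p_xq_x\le1-\delta^2$ for every cell $x$. Take $a$ and $\Delta$ from Lemma \ref{lem:twovar}, and let $D=\sum_x\Delta(p_x,q_x)$, a sum of non-negative terms. Since $\sum_xp_x=k_1^2$ and $\sum_xq_x=k_2^2$, we have
\begin{align}
\sum_x(p_x\log p_x+q_x\log q_x)&=m^2g(\delta)+a(k_1^2+k_2^2-2m^2)+D\nonumber\\
&\ge m^2g(\delta)-4um+D.\label{eq:sumlower}
\end{align}
By the last part of Lemma \ref{lem:twovar}, $p_x^2\le e^8+n^{1/4}\Delta(p_x,q_x)$, and likewise for $q_x$. Summing over $X$ and $Y$ respectively, and using (\ref{eq:orders}), gives
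\begin{equation}\label{eq:squares}
\frac1{k_1^2}\sum_xp_x^2+\frac1{k_2^2}\sum_xq_x^2\le2e^8+\frac{8n^{1/4}D}{m^2}.
\end{equation}

Now apply Lemma \ref{lem:entropy} to both families. The sums $\sum_xp_x\log p_x$ and $\sum_xq_x\log q_x$ are non-negative, by Jensen's inequality, so we may replace their coefficients $-1/k_1$ and $-1/k_2$ by $-1/m$. By (\ref{eq:sumlower}) and (\ref{eq:squares}),
\[
\log(\mu(\A)\mu(\B))\le-\varphi(m,d)+4u-\frac Dm+(1+\log n)\Big(2+2e^8+\frac{8n^{1/4}D}{m^2}\Big).
\]
As $m\ge\sqrt n$ and $n$ is large, the total coefficient of $D$ is negative. Therefore $\log W\le(2+2e^8)(1+\log n)<C_1\log n$, a contradiction.
\end{proof}

The second operation makes one family global, at a small cost to the other. It can of course be applied with the two families exchanged.

\begin{lemma}\label{lem:absorb}
Let $(\A,\B,m,\ell)$ be a configuration of weight $W$. Let $\beta\ge\gamma$, and let $S$ be a $\beta$-kernel of $\A$. Suppose that $h$ is an integer with $0\le h\le\ell$, and that at least half of the members $\tau$ of $\B$ satisfy $|\tau\cap S|\le h$. Then there is a configuration $(\A(S),\B',m,\ell')$ of weight at least $W$, where
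\[
\B'\subset\B,\qquad|\B'|\ge\frac{|\B|}{2h+2},\qquad\ell-h\le\ell'\le\ell.
\]
\end{lemma}
\begin{proof}
If $S=\emptyset$, keep the original configuration. Otherwise, put $h'=\min\{h,|S|\}$. For some $j\le h'$, the family $\B'=\{\tau\in\B:|\tau\cap S|=j\}$ has size at least $|\B|/(2h'+2)$. This is at least $|\B|/(2h+2)$, and also at least $4^{-|S|}|\B|$.

For $\sigma\in\A(S)$ and $\tau\in\B'$, we have $|(S\cup\sigma)\cap\tau|=j+|\sigma\cap\tau|$. So $(\A(S),\B',m,\ell-j)$ is a configuration. Its defect has increased by $|S|$, and $\varphi(m,m-\ell+j)\ge\varphi(m,m-\ell)$. By Lemma \ref{lem:kernel}, its weight is at least $W(\beta/(4e^4))^{|S|}\ge W$.
\end{proof}

Put
\[
h_0=\lceil3\log n\rceil,\qquad\Pi_0=2h_0+2.
\]
We call a configuration \emph{$\beta$-good} if its weight is at least $n^{C_1}$ and both of its families are $(\beta,\Pi_0)$-global.

\begin{proposition}\label{prop:global}
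If $n$ is sufficiently large, then there is no $\gamma$-good configuration.
\end{proposition}
\begin{proof}
We will reduce $\ell$ to zero in two stages. All the configurations which arise have weight at least $n^{C_1}$, so (\ref{eq:orders}) applies to each of them.

Each step of either stage begins in the same way. Let $(\A,\B,m,\ell)$ be $\beta$-good, where $\gamma\le\beta\le e^2\gamma$ and $\ell\ge1$. Both profiles are bounded by $\Pi_0\beta\le n^{1/4}$, so Lemma \ref{lem:common} provides a cell $x$. The link $\A(x)$ is $(\beta,\Pi_0\beta/p_x)$-global, and $\B(x)$ is $(\beta,\Pi_0\beta/q_x)$-global. Since $p_xq_x\ge1/m$, both $p_x$ and $q_x$ are at least $1/(n\Pi_0\beta)$, and one of them is at least $m^{-1/2}$. Exchanging the families if necessary, we obtain:
\begin{equation}\label{eq:links}
\begin{gathered}
\A(x)\textrm{ and }\B(x)\textrm{ are }(\beta,n^2)\textrm{-global,}\\
\textrm{and }\B(x)\textrm{ is }(\beta,\Pi_0\beta\sqrt m)\textrm{-global.}
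\end{gathered}
\end{equation}

In the first stage, $\ell$ is large, and we can afford to let the kernels contribute a few agreements.

\begin{claim}\label{claim:one}
If there is a $\gamma$-good configuration with $\ell>2h_0$, then there is one with a smaller value of $\ell$.
\end{claim}
\begin{proof}[Proof of claim.]
Pass to $(\A(x),\B(x),m-1,\ell-1)$, and let $S$ be a $\gamma$-kernel of $\A(x)$. By (\ref{eq:orders}), $|S|$ is at most twice the order of the board of $\B(x)$. So by (\ref{eq:manyhits}) and (\ref{eq:links}), a random $\tau\in\B(x)$ satisfies
\[
\Pr[|\tau\cap S|\ge h_0]\le n^2(2e^2\gamma/h_0)^{h_0}\le n^2e^{-h_0}<1/2.
\]
Apply Lemma \ref{lem:absorb} with $h=h_0$. We obtain a configuration whose first family $\A_1$ is $(\gamma,1)$-global, and whose forbidden value is at least $\ell-1-h_0\ge h_0$. Call its second family $\B_1$.

Let $T$ be a $\gamma$-kernel of $\B_1$. By the same estimate, at least half of the members of $\A_1$ meet $T$ in at most $h_0$ cells. Apply Lemma \ref{lem:absorb} again, with $h=h_0$ and the families exchanged. The second family is now $(\gamma,1)$-global, and the first is $(\gamma,2h_0+2)$-global. So the resulting configuration is $\gamma$-good, and its forbidden value lies between $0$ and $\ell-1$.
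\end{proof}

In the second stage, the kernels must contribute no agreements at all. We achieve this by increasing $\beta$ slightly, which forces the kernels to be small.

\begin{claim}\label{claim:two}
Let $\gamma\le\beta\le e^2\gamma$, and put $\beta'=\beta e^{1/h_0}$. If there is a $\beta$-good configuration with forbidden value $\ell\ge1$, then there is a $\beta'$-good configuration with forbidden value $\ell-1$.
\end{claim}
\begin{proof}[Proof of claim.]
Pass to $(\A(x),\B(x),m-1,\ell-1)$, and let $S$ be a $\beta'$-kernel of $\A(x)$. Lemma \ref{lem:kernel} and (\ref{eq:links}) give $(\beta')^{|S|}\le n^2\beta^{|S|}$, so $|S|\le2h_0\log n$. By (\ref{eq:onehit}), (\ref{eq:orders}) and (\ref{eq:links}), a random $\tau\in\B(x)$ meets $S$ with probability at most
\[
\frac{e\,\Pi_0\beta^2\sqrt m\,|S|}{(m-1)/2}=O\big(n^{-1/4}\log^3n\big)<1/2.
\]
Apply Lemma \ref{lem:absorb} with $h=0$. We obtain families $\A_1,\B_1$, where $\A_1$ is $(\beta',1)$-global and $\B_1$ is $(\beta,2n^2)$-global.

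Let $T$ be a $\beta'$-kernel of $\B_1$. As before, $|T|\le h_0\log(2n^2)$. By (\ref{eq:onehit}) and (\ref{eq:orders}), a random member of $\A_1$ meets $T$ with probability $O(n^{-1/2}\log^2n)<1/2$. Apply Lemma \ref{lem:absorb} again, with $h=0$ and the families exchanged. Both families are now $(\beta',2)$-global, and the forbidden value is still $\ell-1$.
\end{proof}

Suppose now that a $\gamma$-good configuration exists. By Claim \ref{claim:one}, there is one with $\ell\le2h_0$. Applying Claim \ref{claim:two} at most $2h_0$ times, we reach an $(e^2\gamma)$-good configuration $(\A,\B,m,0)$.

By (\ref{eq:spread}) and (\ref{eq:orders}), a random member of either family contains a given set $S$ of cells with probability at most $n^{-|S|/3}$. Let $U$ be a uniformly random subset of $[n]\times[n]$. By Theorem \ref{thm:spread}, $U$ contains a member of $\A$ with probability greater than $1/2$. Likewise, the complement of $U$ contains a member of $\B$ with probability greater than $1/2$. Both events therefore hold for some $U$. This gives $\sigma\in\A$ and $\tau\in\B$ with $|\sigma\cap\tau|=0$, contrary to the definition of a configuration.
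\end{proof}

\section{A structural result}

We now drop the assumption that the families are global. The following theorem says that a pair which avoids $t-1$, and which is substantially larger than the second construction, must be nearly cross $t$-intersecting.

\begin{theorem}\label{thm:structure}
Let $n$ be sufficiently large, and let $1\le t\le n$. Suppose that $\A,\B\subset S_n$ avoid $t-1$, and that
\[
|\A||\B|\ge n^{C_1+4}(b(n,t)\,n!)^2.
\]
Then $t-K<cn$, and there are subfamilies $\A'\subset\A$ and $\B'\subset\B$, with $|\A'|\ge|\A|/2$ and $|\B'|\ge|\B|/2$, which are cross $(t-K)$-intersecting.
\end{theorem}
\begin{proof}
Put $\ell=t-1$ and $d=n-\ell$. By Lemma \ref{lem:phi}(iii),
\begin{equation}\label{eq:large}
\mu(\A)\mu(\B)\ge n^{C_1+1}e^{-\varphi(n,d)}.
\end{equation}
The left-hand side is at most $1$, so Lemma \ref{lem:phi}(i) implies that $d\ge\sqrt n$. It also implies that $\mu(\A)\mu(\B)\ge4^{1-n}$.

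We decompose $\A$ as in \cite{KZ}. As long as at least half of $\A$ remains, choose a $\gamma$-kernel $S$ of the remaining family, and remove all the remaining members which contain $S$. We call these members a \emph{piece}, with kernel $S$. By Lemma \ref{lem:kernel}, the link of $S$ in this piece is $(\gamma,1)$-global, and has density at least $\gamma^{|S|}\mu(\A)/2$. Let $\A'$ be the union of the pieces, so that $|\A'|\ge|\A|/2$. Decompose $\B$ in the same way, and let $\B'$ be the union of its pieces.

Take a piece of $\A$ with kernel $S$, and a piece of $\B$ with kernel $T$. Let $\A_1$ and $\B_1$ be the corresponding links. Then
\begin{equation}\label{eq:pieces}
1\ge\mu(\A_1)\mu(\B_1)\ge\tfrac14\gamma^{|S|+|T|}\mu(\A)\mu(\B)\ge4^{-n}\gamma^{|S|+|T|}.
\end{equation}
As $\gamma\ge4^{1/c}$, it follows that $|S|+|T|\le cn\le n/2$. In particular, $|S\cap T|<cn$. Both conclusions of the theorem will thus follow from the next claim.

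\begin{claim}
$|S\cap T|\ge t-K$.
\end{claim}
\begin{proof}[Proof of claim.]
Suppose instead that $|S\cap T|\le\ell-2h_1$. The boards of $\A_1$ and $\B_1$ have order at least $n/2$. By (\ref{eq:manyhits}) and the choice of $h_1$, at least half of the members of $\A_1$ meet $T$ in fewer than $h_1$ cells. So there are $i<h_1$ and $\A_2\subset\A_1$, with $|\A_2|\ge|\A_1|/(2h_1)$, such that $|\sigma\cap T|=i$ for all $\sigma\in\A_2$. Similarly, there are $j<h_1$ and $\B_2\subset\B_1$, with $|\B_2|\ge|\B_1|/(2h_1)$, such that $|\tau\cap S|=j$ for all $\tau\in\B_2$. For such $\sigma$ and $\tau$,
\[
|(S\cup\sigma)\cap(T\cup\tau)|=|S\cap T|+i+j+|\sigma\cap\tau|.
\]

Put $m=n-|S\cap T|$ and $\ell'=\ell-|S\cap T|-i-j$. Then $\ell'\ge0$ and $m-\ell'=d+i+j\ge\sqrt n$. Both boards lie in the board of order $m$ obtained by deleting the rows and columns of $S\cap T$. Hence $(\A_2,\B_2,m,\ell')$ is a configuration, with defect at most $|S|+|T|$.

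By Lemma \ref{lem:phi}(i), $\varphi(m,m-\ell')\ge\varphi(m,d)\ge\varphi(n,d)$. So by (\ref{eq:large}) and (\ref{eq:pieces}), the weight of this configuration is at least
\[
\frac{(\gamma e^{-4})^{|S|+|T|}}{16h_1^2}\,\mu(\A)\mu(\B)\,e^{\varphi(n,d)}\ge\frac{n^{C_1+1}}{16h_1^2}\ge n^{C_1}.
\]
Both families are $(\gamma,2h_1)$-global, and $2h_1\le\Pi_0$ for large $n$. The configuration is therefore $\gamma$-good, contradicting Proposition \ref{prop:global}.
\end{proof}

This completes the proof of Theorem \ref{thm:structure}.
\end{proof}

\section{Sharp bounds for pairs of families}

It remains to verify the second construction, and to deduce the results stated in the Introduction. When $r=0$ and $n$ is even, the pair in the following proof is the example from \cite{KLS}.

\begin{lemma}\label{lem:example}
For $3\le t\le n$, there are families $\A,\B\subset S_n$, each of size at least $b(n,t)\,n!/(2n^4)$, such that $|\sigma\cap\tau|\le t-2$ for all $\sigma\in\A$ and $\tau\in\B$.
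\end{lemma}
\begin{proof}
Put $k=\lfloor n/2\rfloor$, $I=[k]$ and $r=\lfloor(t-3)/4\rfloor$. Define
\[
\A=\{\sigma\in S_n:|\sigma(I)\setminus I|=r\},\qquad\B=\{\tau\in S_n:|\tau(I)\cap I|=r\}.
\]
Call a cell $(i,j)$ \emph{crossing} if exactly one of $i,j$ lies in $I$. Each member of $\A$ has exactly $2r$ crossing cells. Each member of $\B$ has exactly $2r+n-2k\le2r+1$ non-crossing cells. Hence $|\sigma\cap\tau|\le4r+1\le t-2$.

Choosing the image of $I$ first, we see that each family has size at least
\[
k!\,(n-k)!\binom kr^2\ge\frac{n!}{2^n}\binom kr^2.
\]
Vandermonde's identity and log-concavity give $\binom kr^2\ge\binom{2k}{2r}/(2r+1)$. Since $2r\le n/2$ and $0\le\lfloor t/2\rfloor-2r\le3$, we also have
\[
\binom{2k}{2r}\ge\frac12\binom n{2r}\ge\frac1{2n^3}\binom n{\lfloor t/2\rfloor}.
\]
As $2r+1\le n$, the result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}.]
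By increasing $C$, we may assume that $n$ is large. For the lower bound, use the stabilizer of $t$ points and Lemma \ref{lem:example}. (If $t\le2$, then $b(n,t)\,n!\le n^2(n-t)!$, so the stabilizer alone suffices.)

For the upper bound, let $\A,\B$ avoid $t-1$. We may assume that $|\A||\B|\ge n^{C_1+4}(b(n,t)\,n!)^2$, as otherwise we are done. If $t\le K$, then
\[
|\A||\B|\le(n!)^2\le n^{2K}((n-t)!)^2.
\]
If $t>K$, apply Theorem \ref{thm:KLMS} to the subfamilies given by Theorem \ref{thm:structure}. This yields
\[
|\A||\B|\le4((n-t+K)!)^2\le4n^{2K}((n-t)!)^2,
\]
as required.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:FR}.]
Let $\ell$ lie in the stated range, and put $t=\ell+1\le s$. Then
\[
\frac{(n-t)!}{n!}\le(e/n)^{t}\le2^{-n}\le b(n,t)\le b(n,s).
\]
So Theorem \ref{thm:main} gives $M(n,t)\le n^{C'}(b(n,s)\,n!)^2$ for an absolute constant $C'$. If $C>C'$, then $\A$ and $\B$ cannot avoid $\ell$.
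\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:iso}.]
We may assume that $n$ is large and that both families are non-empty. If $s+K>n$, then $b(n,s)\ge n^{-K}b(n,n)\ge n^{-K}/(n+1)$, and the bound is trivial.

Otherwise, put $t=s+K$. The families avoid $t-1$, and no pair of their members agrees on $t-K$ or more points. So the conclusion of Theorem \ref{thm:structure} fails, and therefore
\[
|\A||\B|<n^{C_1+4}(b(n,s+K)\,n!)^2\le n^{C_1+4+2K}(b(n,s)\,n!)^2.\qedhere
\]
\end{proof}

\end{document}
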